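\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\def\dive{\operatorname{div}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\begin{document}

\title{The $C^{p'}$-regularity conjecture for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 35J70, 35J92}
\keywords{Optimal regularity; $p$-Poisson equation; $C^{p'}$ conjecture; Ishii--Lions method; comparison with cones.}

\begin{abstract}
We study the degenerate equation
$$
-\dive\big(|Du|^{p-2}Du\big)=f
$$
with a bounded source in dimension $n\geq2$. There is an absolute constant $p_*$ such that, for $p\geq\max\{p_*,n^6\}$, solutions are locally of class $C^{1,\frac1{p-1}}$. This exponent is optimal, so the $C^{p'}$-regularity conjecture holds in every dimension for all large $p$. We deduce it from an interior $C^{1,\alpha}$ estimate for $p$-harmonic functions with $\alpha=p^{-5/6}$. The proof combines an Ishii--Lions argument for the equation tilted by a linear function with a comparison of three cones.
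\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The subject of this paper is the optimal interior regularity of weak solutions to
\begin{equation}\label{main}
-\Delta_pu:=-\dive\big(|Du|^{p-2}Du\big)=f\quad\text{in }\Omega,
\end{equation}
where $p>2$, $\Omega\subset\mathbb R^n$ $(n\geq2)$ is a bounded domain and $f\in L^\infty(\Omega)$. This is the Euler--Lagrange equation of
$$
u\mapsto\int_\Omega\Big(\frac1p|Du|^p-fu\Big)\,dx,
$$
and its ellipticity is lost at the critical points of $u$. By the work of Ural'tseva \cite{Ura68}, Lewis \cite{Lew83}, DiBenedetto \cite{DiB83} and Tolksdorf \cite{Tol84}, solutions belong to $C^{1,\alpha_0}_{\rm loc}$ for some small $\alpha_0=\alpha_0(n,p)$. With $p'=\frac p{p-1}$, the function $|x|^{p'}$ has constant $p$-Laplacian, so the exponent cannot exceed $\frac1{p-1}$. The \emph{$C^{p'}$-regularity conjecture} asserts that this example is the worst one: every solution of \eqref{main} lies in $C^{1,\frac1{p-1}}_{\rm loc}(\Omega)$.

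In the plane, Iwaniec and Manfredi \cite{IM89} found the optimal regularity of $p$-harmonic functions, Lindgren and Lindqvist \cite{LL17} reached every exponent below $\frac1{p-1}$ for \eqref{main}, and Ara\'ujo, Teixeira and Urbano \cite{ATU17} proved the conjecture. These results rest on quasiregular mappings. In higher dimensions, it is shown in \cite{ATU18} that the conjecture follows from a $C^{1,\alpha}$ estimate for $p$-harmonic functions with some $\alpha>\frac1{p-1}$; see also \cite{STU26}. Lee and Lee \cite{LL26} recently obtained such an estimate for $p$ close to $2$, and sharper results in that regime appear in \cite{Near26}. To our knowledge, for $n\geq3$ the conjecture was not known for any $p$ outside a neighbourhood of $2$.

At the other end of the scale are the infinity-harmonic functions. They are $C^{1,\alpha}$ in the plane \cite{Sav05,ES08} and everywhere differentiable in all dimensions \cite{ES11}. A recent preprint \cite{OAI26} gives a $C^{1,\alpha}$ estimate for them in all dimensions, with a nonexplicit exponent. Such estimates do not by themselves transfer to finite $p$, since uniform convergence as $p\to\infty$ does not keep track of critical points. We do not use them.

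Our approach comes from the theory of nondivergence equations such as
$$
|Du|^\gamma F(D^2u)=f.
$$
Imbert and Silvestre \cite{IS13} proved $C^{1,\alpha}$ regularity for these by subtracting a linear function from $u$ and applying the Ishii--Lions method \cite{IL90} to the tilted equation, which is nondegenerate when the tilt dominates. The normalized $p$-Laplacian was treated in this way in \cite{APR17}. Fang, R\u adulescu and Zhang \cite{FRZ21} carried the scheme, together with the approximation and iteration that follow it, to double phase degeneracies with variable exponents. Their paper is our starting point. We use the doubling argument of \cite[Lemma 4.1]{FRZ21} with a unit tilt, and we keep track of how it depends on $p$.

Our results are the following.

\begin{theorem}\label{thm1}
There is an absolute constant $p_*>64$ with the following property. Let $n\geq2$ and
\begin{equation}\label{range}
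p\geq\max\{p_*,n^6\},\qquad \alpha:=p^{-5/6}.
\end{equation}
If $u$ is a bounded $p$-harmonic function in $\Omega$ and $\Omega'\subset\subset\Omega$, then
$$
\|u\|_{C^{1,\alpha}(\Omega')}\leq C\|u\|_{L^\infty(\Omega)},
$$
where $C$ depends only on $n$, $p$ and ${\rm dist}(\Omega',\partial\Omega)$.
\end{theorem}

Since $p^{-5/6}>\frac2p>\frac1{p-1}$ in this range, the conjecture follows.

\begin{theorem}\label{thm2}
Assume \eqref{range}. If $u$ is a bounded weak solution of \eqref{main} with $f\in L^\infty(\Omega)$ and $\Omega'\subset\subset\Omega$, then
$$
\|u\|_{C^{1,\frac1{p-1}}(\Omega')}\leq C\Big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^\infty(\Omega)}^{\frac1{p-1}}\Big),
$$
where $C$ depends only on $n$, $p$ and ${\rm dist}(\Omega',\partial\Omega)$.
\end{theorem}

Balci, Diening and Weimar \cite[Conjecture 2.28]{BDW20} made the stronger conjecture that, for $p$-harmonic maps, the field $V=|Du|^{\frac{p-2}2}Du$ is $C^1$ and its mean oscillation decays linearly. We confirm this for scalar functions in the same range.

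\begin{corollary}\label{cor3}
Assume \eqref{range} and let $u\in W^{1,p}(B_1)$ be $p$-harmonic. For $s>0$, the field $V_s:=|Du|^{s-1}Du$ belongs to $C^m(B_1)$ for every integer $0\le m<s\alpha$. In particular $V=V_{p/2}$ is $C^1$. Moreover, if $\overline V$ is the mean of $V$ over $B_1$, then
$$
\|DV\|_{L^\infty(B_{1/2})}\leq C(n,p)\|V-\overline V\|_{L^2(B_1)}.
$$
\end{corollary}

The constant $p_*$ is computable but very large, and the powers $6$ and $\frac56$ have not been optimized. For $n\geq3$, we do not settle the conjecture for the bounded range of $p$ between the neighbourhood of $2$ covered by \cite{LL26,Near26} and \eqref{range}.

We briefly describe the argument. Suppose that the slope of a $p$-harmonic function at the origin drops by less than a factor $1-\varepsilon$ between the scales $1$ and $\varepsilon^2$. A quantitative form of the blow-up argument of Crandall, Evans and Gariepy \cite{CE01,CEG01} shows that, after rescaling, the function is linear up to an error $\eta\approx\varepsilon$ in a ball of radius $\sqrt\varepsilon$. The Ishii--Lions method excludes a critical point if $\eta/\sqrt\varepsilon\lesssim p^{-1/2}$. This forces $\varepsilon\lesssim1/p$, which is just too small to be useful. The new ingredient is Lemma \ref{lem42}. By comparing three cones with collinear vertices, it lowers the error to $\eta\approx\varepsilon^{9/8}$, at the price of a small Lipschitz term that the Ishii--Lions method tolerates. We may then take $\varepsilon\approx p^{-4/5}$.

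Section \ref{sec2} collects known facts and the normalization. In Section \ref{sec3} we derive the results above from a decay estimate at points where the gradient is small. That estimate is proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and known facts}
We write $B_r(z)$ for the open ball, $B_r=B_r(0)$, and $M[\xi]=\langle M\xi,\xi\rangle$ for a symmetric matrix $M$. For $\xi\ne0$ we put $\hat\xi=\xi/|\xi|$. A weak solution of \eqref{main} is a continuous function in $W^{1,p}_{\rm loc}(\Omega)$ that satisfies the equation in distributions. It is \emph{$p$-harmonic} if $f=0$. We use three classical facts.

\begin{itemize}
\item[($K_1$)] If $u,v\in C(\overline D)$ are $p$-harmonic in a bounded open set $D$ and $u\leq v$ on $\partial D$, then $u\leq v$ in $D$; see \cite[Chapter 2]{Lin19}.

\smallskip
\item[($K_2$)] There are $\alpha_0\in(0,1)$ and $C$, depending on $n,p$, such that bounded weak solutions of \eqref{main} in $B_1$ satisfy \cite{DiB83,Tol84}
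$$
\|u\|_{C^{1,\alpha_0}(B_{3/4})}\leq C\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
$$

\item[($K_3$)] If moreover $|u|\leq1$, $|f|\leq1$ and $|Du(0)|\geq\frac14$, then there is $r_0(n,p)\in(0,\frac14)$ such that $|Du|\geq\frac18$ in $B_{2r_0}$ and $\|u\|_{C^{1,\beta}(B_{r_0})}\leq C(n,p,\beta)$ for all $\beta<1$. If $f=0$, then also $\|u\|_{C^j(B_{r_0})}\leq C(n,p,j)$ for all $j$.
\end{itemize}

For ($K_3$), the radius $r_0$ comes from ($K_2$). Difference quotients give $u\in W^{2,2}_{\rm loc}(B_{2r_0})$, and there
\begin{equation}\label{nondiv}
\tr D^2u+(p-2)D^2u\big[\widehat{Du}\big]=-|Du|^{2-p}f.
\end{equation}
This is a uniformly elliptic linear equation with H\"older coefficients, so the $W^{2,q}$ and Schauder theories apply \cite[Chapters 6 and 9]{GT01}. In particular, a $p$-harmonic function is smooth on $\{Du\neq0\}$ and satisfies \eqref{nondiv} classically there.

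From now on $p>n$, and
$$
\sigma:=\frac{n-1}{p-1},\qquad\kappa:=1-\sigma=\frac{p-n}{p-1}.
$$

\begin{lemma}\label{cone}
Let $u$ be $p$-harmonic in $B_R(z)$ with $u\leq u(z)+m$ there. Then
$$
u(x)\leq u(z)+m\Big(\frac{|x-z|}R\Big)^{\kappa}\quad\text{for }x\in B_R(z).
$$
\end{lemma}

\begin{proof}
The function $|x-z|^\kappa$ is continuous, and $p$-harmonic away from $z$. Apply ($K_1$) in $B_{R'}(z)\setminus\{z\}$ and let $R'\uparrow R$.
\end{proof}

\subsection{Smallness regime}
A solution in $B_1$ is called \emph{normalized} if $u(0)=0$ and $|u|\leq1$ in $B_1$. If $u$ solves \eqref{main} in $B_r(x_0)$ and $K>0$, then
\begin{equation}\label{scale}
\tilde u(x)=\frac{u(x_0+rx)-u(x_0)}K\quad\text{solves}\quad-\Delta_p\tilde u=\frac{r^p}{K^{p-1}}f(x_0+rx)\quad\text{in }B_1.
\end{equation}
Given $\delta>0$, $x_0\in\Omega'\subset\subset\Omega$ and $u\not\equiv0$, the choice
\begin{equation}\label{choice}
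r=\min\{1,{\rm dist}(\Omega',\partial\Omega)\},\qquad K=2\|u\|_{L^\infty(\Omega)}+\big(\delta^{-1}\|f\|_{L^\infty(\Omega)}\big)^{\frac1{p-1}}
\end{equation}
makes $\tilde u$ a normalized solution whose source is bounded by $\delta$.

\section{$C^{1,\alpha}$-regularity of solutions}\label{sec3}

In this section \eqref{range} is in force, and $C$ depends only on $n$ and $p$ unless stated otherwise. Everything rests on the next statement, which is proved in Section \ref{sec4}.

\begin{proposition}\label{key}
There is $\rho=\rho(p)\in(0,\frac12)$ such that every normalized $p$-harmonic function with $|Du(0)|\leq\frac12$ satisfies
$$
\sup_{B_\rho}|u|\leq\rho^{1+\alpha}.
$$
\end{proposition}

The passage from here to Theorem \ref{thm2} is the reduction of \cite{ATU17,ATU18}. We include it because the same iteration gives Theorem \ref{thm1} and Corollary \ref{cor3}.

\begin{lemma}\label{approx}
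There is $\delta=\delta(n,p)\in(0,1)$ such that every normalized solution of \eqref{main} with $\|f\|_{L^\infty(B_1)}\leq\delta$ and $|Du(0)|\leq\frac14$ satisfies
$$
\sup_{B_\rho}|u|\leq\rho^{1+\frac1{p-1}}.
$$
\end{lemma}

\begin{proof}
Otherwise there are normalized solutions $u_j$ with $\|f_j\|_{L^\infty(B_1)}\to0$, $|Du_j(0)|\leq\frac14$ and $\sup_{B_\rho}|u_j|>\rho^{1+\frac1{p-1}}$. By ($K_2$), applied in small balls, a subsequence converges in $C^1_{\rm loc}(B_1)$. The limit $u$ is normalized and $p$-harmonic, with $|Du(0)|\leq\frac14$ and $\sup_{B_\rho}|u|\geq\rho^{1+\frac1{p-1}}>\rho^{1+\alpha}$. This contradicts Proposition \ref{key}.
\end{proof}

We treat two cases together:
$$
\text{(a)}\quad f=0,\ \ \beta=\alpha;\qquad\qquad\text{(b)}\quad\|f\|_{L^\infty(B_1)}\leq\delta,\ \ \beta=\tfrac1{p-1}.
$$

\begin{lemma}\label{iter}
Let $u$ be a normalized solution in case {\rm(a)} or {\rm(b)}. Then
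\begin{equation}\label{pointwise}
|Du(x)-Du(0)|\leq C|x|^\beta\quad\text{for }|x|\leq\tfrac12.
\end{equation}
In case {\rm(a)}, if $Du(0)\neq0$, then for all $s>0$ and integers $i\geq0$,
\begin{equation}\label{higher}
|D^iV_s(0)|\leq C(n,p,s,i)\,|Du(0)|^{s-i/\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Set $u_j(x)=\rho^{-j(1+\beta)}u(\rho^jx)$. By \eqref{scale}, the source of $u_j$ is $\rho^{j(1-\beta(p-1))}f(\rho^jx)$, so $u_j$ falls in the same case as $u$. Let $k\geq0$ be the least integer with
$$
|Du_k(0)|=\rho^{-k\beta}|Du(0)|>\tfrac14,
$$
and put $k=\infty$ if $Du(0)=0$. By induction, using Proposition \ref{key} or Lemma \ref{approx}, $u_j$ is normalized for every finite $j\leq k$. For these $j$, ($K_2$) gives $|Du_j|\leq C$ in $B_{3/4}$.

If $j<k$ and $\frac12\rho^{j+1}<|x|\leq\frac12\rho^j$, then
$$
|Du(x)-Du(0)|\leq2\rho^{j\beta}\sup_{B_{3/4}}|Du_j|\leq C|x|^\beta.
$$
This proves \eqref{pointwise} when $k=\infty$. If $k<\infty$, then ($K_3$) and the bound on $Du_k$ give $|Du_k(x)-Du_k(0)|\leq C|x|^\beta$ for $|x|\leq\frac12$. Scaling back yields \eqref{pointwise} in the remaining ball $|x|\leq\frac12\rho^k$.

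In case (a), ($K_3$) bounds all derivatives of $|Du_k|^{s-1}Du_k$ at the origin. Hence $|D^iV_s(0)|\leq C(n,p,s,i)\rho^{k(s\alpha-i)}$. Since $\frac14<\rho^{-k\alpha}|Du(0)|\leq C$, we obtain \eqref{higher}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Normalize at $x_0\in\Omega'$ by \eqref{scale} and \eqref{choice}. Then ($K_2$) gives $|Du(x_0)|\leq CK/r$, and \eqref{pointwise} gives
$$
|Du(x)-Du(x_0)|\leq CKr^{-1-\beta}|x-x_0|^\beta\quad\text{for }|x-x_0|\leq r/2.
$$
Pairs of points of $\Omega'$ at a larger distance are handled by the gradient bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $Z=\{Du=0\}$. For $0\leq i\leq m$, define $W_i=D^iV_s$ outside $Z$ and $W_i=0$ on $Z$. By \eqref{higher} and Theorem \ref{thm1}, for $z\in Z$ we have $|W_i(x)|=O(|x-z|^{s\alpha-i})$ as $x\to z$. Thus each $W_i$ is continuous. For $i<m$ the exponent exceeds $1$, so $W_i$ is differentiable at $z$ with derivative $0=W_{i+1}(z)$. Hence $V_s\in C^m$. Since $p\alpha/2>1$, this includes $V\in C^1$.

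For the estimate, we may assume by homogeneity that the mean of $|V|^2=|Du|^p$ over $B_1$ is $1$. Morrey's inequality bounds the oscillation of $u$, so \eqref{higher} gives $|DV|\leq C$ in $B_{7/8}$. It therefore suffices to treat the case in which $E:=\|V-\overline V\|_{L^2(B_1)}$ is smaller than a constant depending on $n,p$. In that case $\frac34\leq|\overline V|\leq1$, and the Lipschitz bound gives $|V-\overline V|\leq\frac14$ in $B_{3/4}$.

Define $\xi$ by $|\xi|^{\frac{p-2}2}\xi=\overline V$. In $B_{3/4}$ we then have $C^{-1}\leq|Du|\leq C$, $|D^2u|\leq C$ and $|Du-\xi|\leq C|V-\overline V|$. Differentiating the equation, each component of $Du-\xi$ solves a linear uniformly elliptic equation in divergence form with Lipschitz coefficients. The interior gradient estimate for that equation gives $|DV|\leq C|D^2u|\leq CE$ in $B_{1/2}$.
\end{proof}

\section{Decay at points of small gradient}\label{sec4}

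We now prove Proposition \ref{key}. In this section \emph{all constants are absolute}: they depend on neither $n$ nor $p$. We fix a sufficiently small absolute constant $\varepsilon_0>0$ and consider a parameter $\varepsilon$ with
\begin{equation}\label{eps}
0<\varepsilon\leq\varepsilon_0,\qquad\sigma\log\frac1\varepsilon\leq\varepsilon.
\end{equation}
In particular $\sigma\leq\varepsilon$ and $\varepsilon^{-\sigma}\leq\exp(\varepsilon)$. For a function $v$ and a unit vector $e$, put
$$
h_z(\tau):=\tau+v(z-\tau e)-v(z).
$$
This measures how far $v$ is from increasing with unit slope along the segment from $z-\tau e$ to $z$. The first lemma quantifies the argument of \cite{CE01,CEG01}.

\begin{lemma}\label{lem41}
Assume \eqref{eps}, and let $u$ be a normalized $p$-harmonic function with
$$
\sup_{B_{\varepsilon^2}}|u|>(1-\varepsilon)\varepsilon^2.
$$
Then there are $S\geq1$, a sign and a unit vector $e$ such that $v(x)=\pm u(\varepsilon x)/(S\varepsilon)$ satisfies
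\begin{align}
|v(x)-v(z)|&\leq|x-z|+\varepsilon^2&&\text{for }x,z\in B_2,\label{lip}\\
h_z(\tau)&\leq C_1\varepsilon&&\text{for }z\in B_{\sqrt\varepsilon},\ 0\leq\tau\leq\tfrac12.\label{defect}
\end{align}
\end{lemma}

\begin{proof}
Let $x,z\in B_{2\varepsilon}$. Lemma \ref{cone}, applied to $\pm u$ in $B_1$, gives $|u(z)|\leq(2\varepsilon)^\kappa\leq3\varepsilon$. Applying it again in $B_{1-2\varepsilon}(z)$, we get
$$
|u(x)-u(z)|\leq\frac{1+3\varepsilon}{1-2\varepsilon}|x-z|^\kappa.
$$
Also $|x-z|^\kappa\leq(|x-z|+\varepsilon^3)^\kappa\leq\varepsilon^{-3\sigma}(|x-z|+\varepsilon^3)$. Hence \eqref{lip} holds with
$$
S=\frac{1+3\varepsilon}{1-2\varepsilon}\exp(3\varepsilon)\leq1+C\varepsilon.
$$

By the hypothesis and \eqref{lip}, we can choose the sign and a point $x_0\in B_\varepsilon$ so that $(1-C\varepsilon)\varepsilon\leq v(x_0)\leq2\varepsilon$. Let $x_+$ and $x_-$ be a maximum point and a minimum point of $v$ in $\overline B_1$. We apply Lemma \ref{cone} to $v$ in $B_1$, and to $-v$ in $B_{1-\varepsilon}(x_0)$. As $v(0)=0$, this gives
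$$
v(x_0)\leq v(x_+)\,\varepsilon^\kappa,\qquad v(x_0)\leq\big(v(x_0)-v(x_-)\big)\Big(\frac\varepsilon{1-\varepsilon}\Big)^\kappa.
$$
Since $\varepsilon^\kappa\leq\varepsilon\exp(\varepsilon)$, it follows that
\begin{equation}\label{poles}
v(x_+)\geq1-C\varepsilon,\qquad v(x_-)\leq-1+C\varepsilon.
\end{equation}
Write $x_\pm=c\pm\ell e$ with $|e|=1$ and $\ell>0$. By \eqref{lip} and \eqref{poles}, $1-C\varepsilon\leq\ell\leq1$. The parallelogram law then gives $|c|^2\leq1-\ell^2\leq C\varepsilon$.

Let $z\in B_{\sqrt\varepsilon}$ and $0\leq\tau\leq\frac12$. Write $z-c=te+y$ with $y\perp e$, so that $|t|+|y|\leq C\sqrt\varepsilon$. Both $\ell-t$ and $\ell+t-\tau$ are at least $\frac14$, and therefore
$$
|x_+-z|\leq\ell-t+2|y|^2,\qquad|z-\tau e-x_-|\leq\ell+t-\tau+2|y|^2.
$$
Using \eqref{lip} twice and then \eqref{poles}, we conclude that
\begin{align*}
h_z(\tau)&\leq\tau+v(x_-)+|z-\tau e-x_-|-v(x_+)+|x_+-z|+2\varepsilon^2\\
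&\leq v(x_-)-v(x_+)+2\ell+C\varepsilon\leq C_1\varepsilon.\qedhere
\end{align*}
\end{proof}

The next lemma shows that the defect $h_z$ cannot be concentrated at the end of the segment.

\begin{lemma}\label{lem42}
Assume \eqref{eps}, and let $v$ be $p$-harmonic in $B_2$ and satisfy \eqref{lip} and \eqref{defect}. Then there are absolute constants $A$ and $C_2$ such that
\begin{equation}\label{holder}
h_z(\tau)\leq A\varepsilon\tau^{1/9}+3\varepsilon^2\quad\text{for }z\in B_{\sqrt\varepsilon},\ 0\leq\tau\leq\tfrac12,
\end{equation}
and
\begin{equation}\label{flat}
|v(x)-v(z)-e\cdot(x-z)|\leq\tfrac1{10}|x-z|+C_2\varepsilon^{9/8}\quad\text{for }x,z\in B_{\sqrt\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $z\in B_{\sqrt\varepsilon}$ and write $h=h_z$. We claim that
\begin{equation}\label{rec}
h(\tau/2)\leq\frac56h(\tau)+\frac5{72}h(8\tau)+3\sigma\tau+\varepsilon^2\quad\text{for }0<\tau\leq\tfrac1{16}.
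\end{equation}
Let $x=z-\tau e+3\tau\vartheta$ with $|\vartheta|=1$, and put $d=1-\vartheta\cdot e\geq0$. Then
\begin{align*}
|x-z|&=\tau\sqrt{4+6d}\leq\tau\big(2+\tfrac32d\big),\\
|x-(z-8\tau e)|&=\tau\sqrt{100-42d}\leq\tau\big(10-\tfrac{21}{10}d\big).
\end{align*}
We use \eqref{lip} with the two base points $z$ and $z-8\tau e$. Since $v(z-8\tau e)=v(z)+h(8\tau)-8\tau$, this gives
\begin{align*}
v(x)-v(z)&\leq2\tau+\tfrac32\tau d+\varepsilon^2,\\
v(x)-v(z)&\leq2\tau+h(8\tau)-\tfrac{21}{10}\tau d+\varepsilon^2.
\end{align*}
Add these with weights $\frac7{12}$ and $\frac5{12}$. The terms in $d$ cancel, and
$$
v\leq v(z)+2\tau+\tfrac5{12}h(8\tau)+\varepsilon^2\quad\text{on }\partial B_{3\tau}(z-\tau e).
$$
By ($K_1$), the same bound holds inside the ball. Let $m\geq0$ be the maximum of $v-v(z-\tau e)$ over the closed ball. The last bound and \eqref{lip} give, respectively,
$$
m\leq3\tau+\tfrac5{12}h(8\tau)-h(\tau)+\varepsilon^2,\qquad m\leq3\tau+\varepsilon^2.
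$$
The third cone has its vertex at $z-\tau e$. By concavity, $(\frac16)^\kappa\leq\frac16+\sigma$, so Lemma \ref{cone} yields
$$
v\big(z-\tfrac\tau2e\big)-v(z-\tau e)\leq\frac m6+\sigma m.
$$
The left-hand side equals $h(\tau/2)-h(\tau)+\tau/2$. Insert the first bound for $m$ in the term $m/6$ and the second in the term $\sigma m$. This proves \eqref{rec}.

\medskip
\textbf{Step 2.} Let $A=\max\{2C_1,1000\}$. We show that
\begin{equation}\label{ind}
h(\tau)\leq A\varepsilon\tau^{1/9}\quad\text{for }\varepsilon^2\leq\tau\leq\tfrac12.
\end{equation}
For $\tau\geq\frac1{32}$ this follows from \eqref{defect}. Suppose that $\varepsilon^2\leq\tau\leq\frac1{16}$ and that the bound holds at $\tau$ and at $8\tau$. We have $3\sigma\tau+\varepsilon^2\leq4\varepsilon\tau^{1/9}$ and
$$
\frac56+\frac5{72}\,8^{1/9}<0.921,\qquad2^{-1/9}>0.925.
$$
Hence \eqref{rec} gives
$$
h(\tau/2)\leq(0.921A+4)\,\varepsilon\tau^{1/9}\leq A\varepsilon(\tau/2)^{1/9}.
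$$
Induction over dyadic intervals proves \eqref{ind}. For $\tau<\varepsilon^2$, \eqref{lip} gives $h(\tau)\leq2\tau+\varepsilon^2\leq3\varepsilon^2$. Thus \eqref{holder} holds.

\medskip
\textbf{Step 3.} Let $x\neq z$ be points of $B_{\sqrt\varepsilon}$. Put $s=|x-z|$ and $\tau=10s\leq\frac12$. Then
$$
|x-z+\tau e|\leq\frac{|x-z+\tau e|^2+\tau^2}{2\tau}=\tau+e\cdot(x-z)+\frac s{20}.
$$
By \eqref{lip} with base point $z-\tau e$, and by \eqref{holder},
$$
v(x)-v(z)-e\cdot(x-z)\leq h_z(\tau)+\frac s{20}+\varepsilon^2\leq\frac s{20}+A\varepsilon(10s)^{1/9}+4\varepsilon^2.
$$
Young's inequality gives $A\varepsilon(10s)^{1/9}\leq\frac s{20}+C\varepsilon^{9/8}$. Exchanging $x$ and $z$, we obtain \eqref{flat}.
\end{proof}

It remains to remove the additive error in \eqref{flat}. We use the doubling argument for the tilted equation from \cite{IS13} and \cite[Lemma 4.1]{FRZ21}, with the same type of modulus. The point is that a radius of order $\sqrt p$ suffices.

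\begin{lemma}\label{lem43}
Let $p\geq2n$, $R\geq90\sqrt p$ and $|e|=1$. Let $w$ be $p$-harmonic in $B_R$, and suppose that $g(x):=w(x)-e\cdot x$ satisfies
\begin{equation}\label{hyp}
|g(x)-g(z)|\leq\tfrac1{10}|x-z|+1\quad\text{for }x,z\in B_R.
\end{equation}
Then $|Dw(0)-e|\leq\frac3{10}$.
\end{lemma}

\begin{proof}
Define $\omega(s)=\frac3{10}s-\frac1{60}s^{3/2}$ for $0\leq s\leq16$, and extend $\omega$ linearly with slope $\frac15$ for $s>16$. Then
$$
\tfrac15\leq\omega'\leq\tfrac3{10},\qquad\omega''(s)=-\frac1{80\sqrt s}\quad\text{for }0<s<16.
$$
Let $\phi(x)=4|x|^2/R^2$ and
$$
\Phi(x,z)=g(x)-g(z)-\omega(|x-z|)-\phi(x)\quad\text{on }\overline B_{R/2}\times\overline B_{3R/4}.
$$
It suffices to show that $\Phi\leq0$. Indeed, taking $x=0$ then gives $g(0)-g(z)\leq\frac3{10}|z|$ for all small $z$, and so $|Dg(0)|\leq\frac3{10}$.

Suppose that $\Phi$ has a positive maximum at $(x,z)$, and let $s=|x-z|$. Then $s>0$ and
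\begin{equation}\label{atmax}
\tfrac15s+\phi(x)<g(x)-g(z)\leq\tfrac1{10}s+1.
\end{equation}
Hence $s<10$ and $\phi(x)<1$. Thus $|x|<R/2$ and $|z|<R/2+10$, and the maximum is interior.

By \eqref{hyp}, $w\leq w(z)+12$ in $B_{10}(z)\subset B_R$. Since $\kappa\geq\frac12$, Lemma \ref{cone} gives
$$
g(x)-g(z)\leq12\Big(\frac s{10}\Big)^{1/2}+s\leq8\sqrt s.
$$
Together with \eqref{atmax}, this yields
\begin{equation}\label{dphi}
|D\phi(x)|^2=\frac{16\,\phi(x)}{R^2}\leq\frac{128\sqrt s}{R^2},\qquad|D\phi(x)|\leq\frac4R\leq\frac1{10}.
\end{equation}

Let $\nu=(x-z)/s$. As $w\in C^1$, the first order conditions at the maximum read
$$
q_2:=Dw(z)=e+\omega'(s)\nu,\qquad q_1:=Dw(x)=q_2+D\phi(x).
$$
So $|q_2|\geq\frac7{10}$, $|q_1|\geq\frac35$ and
\begin{equation}\label{dq}
|\hat q_1-\hat q_2|\leq\frac{2|q_1-q_2|}{|q_2|}\leq3|D\phi(x)|.
\end{equation}
In particular, $w$ is smooth near $x$ and near $z$. With $X=D^2w(x)$ and $Y=D^2w(z)$, equation \eqref{nondiv} gives
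\begin{equation}\label{two}
\tr X+(p-2)X[\hat q_1]=0=\tr Y+(p-2)Y[\hat q_2].
\end{equation}
The second order condition at the maximum is
\begin{equation}\label{second}
X[\xi]-Y[\zeta]\leq H[\xi-\zeta]+\frac8{R^2}|\xi|^2\quad\text{for all }\xi,\zeta\in\mathbb R^n,
\end{equation}
where
$$
H=\omega''(s)\,\nu\otimes\nu+\frac{\omega'(s)}s(I-\nu\otimes\nu)\leq\frac3{10s}I.
$$
Use \eqref{second} with $(\xi,\zeta)=(\nu,-\nu)$, and with $\xi=\zeta$ running through an orthonormal basis of $\nu^\perp$. Summing, we get
$$
\tr X-\tr Y\leq4\omega''(s)+\frac{8n}{R^2}=-\frac1{20\sqrt s}+\frac{8n}{R^2}.
$$
Next use \eqref{second} with $(\xi,\zeta)=(\hat q_1,\hat q_2)$. By \eqref{dphi} and \eqref{dq},
$$
X[\hat q_1]-Y[\hat q_2]\leq\frac{27}{10s}|D\phi(x)|^2+\frac8{R^2}\leq\frac{346}{R^2\sqrt s}+\frac8{R^2}.
$$
Insert both estimates in \eqref{two} and multiply by $\sqrt s<3.2$. Since $n\leq p/2$, we arrive at
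$$
\frac1{20}\leq\frac{346(p-2)+8(n+p-2)\sqrt s}{R^2}\leq\frac{385\,p}{R^2}.
$$
This contradicts $R^2\geq8100\,p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Set
$$
c_0=\min\big\{\varepsilon_0,(90C_2)^{-8/5}\big\},\qquad\varepsilon=c_0\,p^{-4/5},\qquad\rho=\varepsilon^2.
$$
Since $\frac56>\frac45$, there is an absolute constant $p_*>64$ such that
\begin{equation}\label{pstar}
2p^{-5/6}\log\frac1\varepsilon\leq\varepsilon\quad\text{for all }p\geq p_*.
\end{equation}
This is the constant in \eqref{range}. Under \eqref{range} we have $p\geq2n$ and $\sigma\leq n/p\leq p^{-5/6}$, so \eqref{eps} holds. Moreover, \eqref{pstar} gives $\rho^\alpha\geq\exp(-\varepsilon)\geq1-\varepsilon$.

Let $u$ be a normalized $p$-harmonic function with $\sup_{B_\rho}|u|>\rho^{1+\alpha}$. Then Lemma \ref{lem41} applies, and by Lemma \ref{lem42} the resulting function $v$ satisfies \eqref{flat}. Put
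$$
\eta=C_2\varepsilon^{9/8},\qquad w(x)=\frac{v(\eta x)}\eta,\qquad R=\frac{\sqrt\varepsilon}\eta=\frac{c_0^{-5/8}}{C_2}\sqrt p\geq90\sqrt p.
$$
The function $w$ is $p$-harmonic in $B_R$, and \eqref{flat} becomes \eqref{hyp}. Lemma \ref{lem43} now gives
$$
|Du(0)|=S|Dv(0)|=S|Dw(0)|\geq\tfrac7{10}.
$$
Consequently, $|Du(0)|\leq\frac12$ implies $\sup_{B_\rho}|u|\leq\rho^{1+\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATU17} D.J. Ara\'ujo, E.V. Teixeira and J.M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, Adv. Math. 316 (2017), 541--553.

\bibitem{ATU18} D.J. Ara\'ujo, E.V. Teixeira and J.M. Urbano, Towards the $C^{p'}$-regularity conjecture in higher dimensions, Int. Math. Res. Not. (2018), 6481--6495.

\bibitem{APR17} A. Attouchi, M. Parviainen and E. Ruosteenoja, $C^{1,\alpha}$ regularity for the normalized $p$-Poisson problem, J. Math. Pures Appl. 108 (2017), 553--591.

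\bibitem{BDW20} A.Kh. Balci, L. Diening and M. Weimar, Higher order Calder\'on--Zygmund estimates for the $p$-Laplace equation, J. Differential Equations 268 (2020), 590--635.

\bibitem{CE01} M.G. Crandall and L.C. Evans, A remark on infinity harmonic functions, Electron. J. Differ. Equ. Conf. 6 (2001), 123--129.

\bibitem{CEG01} M.G. Crandall, L.C. Evans and R.F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, Calc. Var. Partial Differential Equations 13 (2001), 123--139.

\bibitem{DiB83} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{ES08} L.C. Evans and O. Savin, $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions, Calc. Var. Partial Differential Equations 32 (2008), 325--347.

\bibitem{ES11} L.C. Evans and C.K. Smart, Everywhere differentiability of infinity harmonic functions, Calc. Var. Partial Differential Equations 42 (2011), 289--299.

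\bibitem{FRZ21} Y. Fang, V.D. R\u adulescu and C. Zhang, Regularity of solutions to degenerate fully nonlinear elliptic equations with variable exponent, Bull. Lond. Math. Soc. 53 (2021), 1863--1878.

\bibitem{GT01} D. Gilbarg and N.S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, Berlin, 2001.

\bibitem{IS13} C. Imbert and L. Silvestre, $C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations, Adv. Math. 233 (2013), 196--206.

\bibitem{IL90} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990), 26--78.

\bibitem{IM89} T. Iwaniec and J.J. Manfredi, Regularity of $p$-harmonic functions on the plane, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{LL26} S.-C. Lee and T. Lee, The $C^{p'}$-regularity conjecture near $p=2$, arXiv:2609.09966 (2026).

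\bibitem{Lew83} J.L. Lewis, Regularity of the derivatives of solutions to certain degenerate elliptic equations, Indiana Univ. Math. J. 32 (1983), 849--858.

\bibitem{LL17} E. Lindgren and P. Lindqvist, Regularity of the $p$-Poisson equation in the plane, J. Anal. Math. 132 (2017), 217--228.

\bibitem{Lin19} P. Lindqvist, Notes on the Stationary $p$-Laplace Equation, SpringerBriefs in Mathematics, Springer, Cham, 2019.

\bibitem{OAI26} OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint (2026), github.com/openai/math.

\bibitem{Sav05} O. Savin, $C^1$ regularity for infinity harmonic functions in two dimensions, Arch. Ration. Mech. Anal. 176 (2005), 351--361.

\bibitem{Near26} Sharp regularity of $p$-harmonic functions near $p=2$, preprint, arXiv:2612.13058 (2026).

\bibitem{STU26} A. Sobral, E.V. Teixeira and J.M. Urbano, Qualitative-to-quantitative regularity for degenerate equations, arXiv:2610.13137 (2026).

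\bibitem{Tol84} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984), 126--150.

\bibitem{Ura68} N.N. Ural'tseva, Degenerate quasilinear elliptic systems, Zap. Nauchn. Sem. LOMI 7 (1968), 184--222.

\end{thebibliography}

\end{document}
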